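# Nilpotent groups are not determined by their C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct non-isomorphic finitely generated torsion-free nilpotent groups of class 3 with isomorphic C\*-algebras. This disproves the C\*-superrigidity conjecture for nilpotent groups, in the smallest possible class. We also construct a continuum of pairwise non-isomorphic simply connected nilpotent Lie groups with the same C\*-algebra. The discrete construction further gives non-isomorphic, torsion-free, finitely presented ICC groups with property (T) whose full C\*-algebras, reduced C\*-algebras and von Neumann algebras are isomorphic.

## 1. Introduction

The C\*-algebra of an extension of a group $L$ by an abelian group $M$ is a twisted transformation group algebra $C_0(\widehat M)\rtimes_\eta L$. For central extensions of smooth groups, Echterhoff and Williams [EW] describe this algebra, up to Morita equivalence, in terms of the extension. We study the converse question: does the algebra determine the group? Nilpotent groups, being iterated central extensions, are the basic test case.

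### Previous results

A discrete group $G$ is *C\*-superrigid* if $C_r^*(G)\cong C^*_r(H)$ implies $G\cong H$. This is known for:

- torsion-free abelian groups (Scheinberg [Sc]);
- finitely generated torsion-free nilpotent groups of class 2 (Eckhardt and Raum [ER]);
- free nilpotent groups (Omland [Om]).

It was conjectured for all finitely generated torsion-free nilpotent groups; see the introduction of [Om]. The first torsion-free groups that are not C\*-superrigid were found recently by Curda, Hua and Slutsky [CHS]. Their examples are free products, and hence non-amenable.

For Lie groups, Rosenberg [Ro] observed that non-isomorphic simply connected solvable groups can have isomorphic C\*-algebras. In the nilpotent case the known results are positive. Beltiță and Beltiță proved rigidity for simply connected nilpotent groups of dimension at most 5 and for Heisenberg groups [BB1, BB2].

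### New results

**Theorem A.** *There are non-isomorphic finitely generated torsion-free nilpotent groups $G,H$, of class 3 and Hirsch length 31, with $C^*(G)\cong C^*(H)$. Even their pro-2 completions are non-isomorphic. For every $n$ there are $n$ pairwise non-isomorphic finitely generated torsion-free nilpotent groups of class 3 with isomorphic C\*-algebras.*

By [ER], class 3 is optimal. To our knowledge these are the first torsion-free amenable groups that are not C\*-superrigid.

**Theorem B.** *There are two simply connected nilpotent Lie groups of dimension 11 that have isomorphic C\*-algebras and centres of different dimensions. In dimension 22 there is a continuum of pairwise non-isomorphic simply connected nilpotent Lie groups with isomorphic C\*-algebras.*

**Theorem C.** *There are non-isomorphic, torsion-free, finitely presented ICC groups $G,H$ with property (T), and an isomorphism $C^*(G)\cong C^*(H)$ preserving the canonical traces. Hence also $C^*_r(G)\cong C^*_r(H)$ and $L(G)\cong L(H)$.*

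Connes' rigidity conjecture was disproved by Zhou [Zh] and, independently, by OpenAI (see the account in [Zh]). Those examples are built on infinite normal torsion subgroups. Theorem C shows that torsion is not needed.

### Method

For Theorems A and C we twist a semidirect product $\Gamma=M\rtimes L$ by an invariant line bundle on $\widehat M$. This produces another extension $\Gamma_B$, whose C\*-algebra is the endomorphism algebra of a projective $C^*(\Gamma)$-module (§2). That invariant line bundles give such Morita equivalences is familiar from the equivariant Brauer group [CKRW]. The cocycle involved is the classical cocycle of quadratic refinements, and versions of it for torsion modules appear in [EG] and [Zh].

The main step is to pass from Morita equivalence to isomorphism, by showing that the module is free. This is a question of unstable K-theory, since these algebras have one-dimensional representations. We settle it by showing that certain central group elements are homotopic to 1 in the unitary group of a group C\*-algebra, without passing to matrices (§3). The examples are built in §§4–6.

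Theorem B is proved independently in §7. As in [Ro] and [Zh], we use a nonlinear conjugacy between linear actions. The new point is that such a conjugacy exists for unipotent actions.

**Notation.** We write $\mathbf e(s)=e^{2\pi is}$ and $[g,h]=ghg^{-1}h^{-1}$. Homotopy of unitaries is written $\simeq$. For a projection $P\in M_n(D)$, we write $P\sim1$ if $P=vv^*$ for a column $v\in D^n$ with $v^*v=1$. The symbols $\mathbb Z_2,\mathbb Q_2$ denote the 2-adic integers and numbers.

## 2. Twisting by a line bundle

Let a countable group $L$ act on a free abelian group $M$ of finite rank, and put $\Gamma=M\rtimes L$. Let
$$V=\operatorname{Hom}(M,\mathbb R),\qquad \Lambda=\operatorname{Hom}(M,\mathbb Z),\qquad \widehat M=V/\Lambda .$$
We regard elements of $M\otimes\mathbb R$ as linear forms on $V$, and elements of $M\otimes M$ as bilinear forms on $V$. The group $L$ acts on functions on $V$ by $(k\xi)(x)=\xi(k^{-1}x)$.

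Call $B\in M\otimes M$ *admissible* if $S_k=kB-B$ is symmetric for every $k\in L$. In that case $\lambda\mapsto\frac12S_k(\lambda,\lambda)$ is additive modulo $\mathbb Z$ on $\Lambda$. So there is a unique $d(k)\in\frac12M/M$ with
$$d(k)(\lambda)\equiv\tfrac12S_k(\lambda,\lambda)\pmod{\mathbb Z}\qquad(\lambda\in\Lambda).$$
Since $S_{kl}=S_k+kS_l$, the map $d$ is a 1-cocycle. Therefore
$$\Gamma_B=\{(m,k)\in\tfrac12M\rtimes L:\ m+M=d(k)\}$$
is a group. It is an extension of $L$ by $M$. Both $\Gamma$ and $\Gamma_B$ have finite index in $\frac12M\rtimes L$, and both are torsion-free if $L$ is.

For any $B\in M\otimes M$, let $\mathcal L_B$ be the space of continuous functions $\xi:V\to\mathbb C$ with
$$\xi(x+\lambda)=\mathbf e(B(\lambda,x))\,\xi(x)\qquad(\lambda\in\Lambda).$$
These are the sections of a line bundle on $\widehat M$. A partition of unity gives a *frame*, that is, $\xi_1,\dots,\xi_n\in\mathcal L_B$ with $\sum|\xi_i|^2=1$. A frame defines a projection
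$$P_B=(\bar\xi_i\xi_j)_{i,j}\in M_n(C(\widehat M))\subset M_n(C^*(\Gamma)).$$

**Proposition 2.1.** *If $B$ is admissible, then $C^*(\Gamma_B)\cong P_BM_n(C^*(\Gamma))P_B$. If moreover $P_B\sim1$ over $C^*(\Gamma)$, then there is an isomorphism $C^*(\Gamma_B)\cong C^*(\Gamma)$ preserving the canonical traces.*

*Proof.* We work in the algebraic crossed product $\bigoplus_{k\in L}C_b(V)u_k$. For $g=(m,k)\in\Gamma_B$ put
$$\varphi_g(x)=\mathbf e\big(m(x)-\tfrac12S_k(x,x)\big),\qquad w_g=\varphi_gu_k .$$
The identity $S_{kl}=S_k+kS_l$ gives $w_gw_h=w_{gh}$. Consider the \*-subalgebras
$$\mathcal C=\sum_kC(\widehat M)u_k,\qquad \mathcal C_B=\sum_gC(\widehat M)w_g .$$
They are copies of the dense subalgebras $\operatorname{span}C^*(M)\Gamma$ and $\operatorname{span}C^*(M)\Gamma_B$. Their enveloping C\*-algebras are $C^*(\Gamma)$ and $C^*(\Gamma_B)$.

Since $S_k$ is symmetric and $m(\lambda)-\frac12S_k(\lambda,\lambda)\in\mathbb Z$, we have
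$$\varphi_g(x+\lambda)=\mathbf e(-S_k(\lambda,x))\,\varphi_g(x).$$
If $\eta\in\mathcal L_B$, then $k\eta\in\mathcal L_{kB}$, and so $\eta^g:=\varphi_g\cdot k\eta$ lies in $\mathcal L_B$. Thus for $\xi,\eta\in\mathcal L_B$,
$$\bar\xi\, w_g\,\eta=(\bar\xi\eta^g)\,u_k\in\mathcal C,\qquad \xi\, u_k\,\bar\eta=(\xi\overline{\eta^g})\,w_g\in\mathcal C_B .$$
Because $\sum|\xi_i|^2=1$, the formulas
$$\pi(a)=(\bar\xi_ia\xi_j)_{i,j},\qquad\rho(b)=(\xi_ib\bar\xi_j)_{i,j}$$
define \*-homomorphisms $\pi:\mathcal C_B\to P_BM_n(\mathcal C)P_B$ and $\rho:\mathcal C\to M_n(\mathcal C_B)$. Both extend to the completions.

For $b\in M_n(\mathcal C)$ we have $\pi(\sum_{i,j}\xi_ib_{ij}\bar\xi_j)=P_BbP_B$. Hence the extension of $\pi$ maps onto $P_BM_n(C^*(\Gamma))P_B$. It is injective because
$$(\mathrm{id}\otimes\rho)(\pi(a))=\zeta a\zeta^*,$$
where the column $\zeta=(\bar\xi_i\xi_{i'})_{(i,i')}\in C(\widehat M)^{n^2}$ satisfies $\zeta^*\zeta=1$.

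Let $\tau$ be the canonical trace of $C^*(\Gamma)$. Then $(\operatorname{Tr}\otimes\tau)(\pi(w_g))$ vanishes if $k\ne1$, and equals $\int_{\widehat M}\mathbf e(m(x))\,dx$ if $k=1$. So $(\operatorname{Tr}\otimes\tau)\circ\pi$ is the canonical trace of $C^*(\Gamma_B)$. If $P_B=vv^*$ and $v^*v=1$, then $a\mapsto v^*\pi(a)v$ is the required isomorphism. ∎

By the GNS construction, such an isomorphism also identifies the reduced C\*-algebras and the von Neumann algebras.

## 3. Making the line bundle free

### 3.1. A criterion

Let $c$ be a central unitary in a unital C\*-algebra $D$. For $s\in\mathbb R$, let $I_s$ be the closed ideal generated by $c-\mathbf e(s)$.

**Lemma 3.1.** *Let $F:[\theta,\theta+1]\to D$ be continuous, with $F(\theta+1)-F(\theta)\in I_\theta$. There is a unique $F^\flat\in D$ such that $F^\flat-F(s)\in I_s$ for all $s$. The map $F\mapsto F^\flat$ is a unital \*-homomorphism.*

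*Proof.* Every irreducible representation of $D$ kills some $I_s$, so $\|y\|=\sup_s\|y+I_s\|$ for $y\in D$. This gives uniqueness and the algebraic properties. It also shows that the paths $F$ for which $F^\flat$ exists form a closed subspace.

For $f\in C(\mathbb T)$ and $y\in D$, this subspace contains $F(s)=f(\mathbf e(s))y$, with $F^\flat=f(c)y$. Hence it contains all loops. It also contains $(s-\theta)(c-\mathbf e(\theta))y$, which is congruent modulo $I_s$ to the loop $(s-\theta)(\mathbf e(s)-\mathbf e(\theta))y$. So it contains $(s-\theta)y'$ for every $y'\in I_\theta$. Every $F$ in the statement is the sum of such a path and a loop. ∎

**Proposition 3.2.** *Let $B=\sum_ra_r\otimes b_r$ be admissible, and let $N\le\Gamma$ be a subgroup whose centre contains all $a_r$ and $b_r$. Suppose that for each $r$ there is $\theta\in\mathbb R$ such that*
$$b_r\simeq1\quad\text{in the unitary group of}\quad C^*(N)/\langle a_r-\mathbf e(\theta)\rangle .$$
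*Then there is an isomorphism $C^*(\Gamma_B)\cong C^*(\Gamma)$ preserving the canonical traces.*

*Proof.* Choose $\eta_1,\dots,\eta_n\in C(\mathbb R\times\mathbb T)$ with $\eta_i(s+1,z)=z\,\eta_i(s,z)$ and $\sum|\eta_i|^2=1$. Fix one summand $a\otimes b$. The functions $x\mapsto\eta_i(a(x),\mathbf e(b(x)))$ form a frame for $\mathcal L_{a\otimes b}$. The entries of the resulting projection $P_{a\otimes b}$ are continuous functions of the unitaries $a$ and $b$, so they are central in $D=C^*(N)$.

We apply Lemma 3.1 with $c=a$. Paths of unitaries starting at 1 lift from quotients. So there is a path $\gamma:[\theta,\theta+1]\to U(D)$ with $\gamma(\theta)=1$ and $\gamma(\theta+1)-b\in I_\theta$. We may therefore define
$$v_i=\big(s\mapsto\eta_i(s,b)^*\gamma(s)\big)^\flat .$$
Computing modulo each $I_s$ gives $\sum v_i^*v_i=1$ and $(v_iv_j^*)_{i,j}=P_{a\otimes b}$.

Products of frames for $\mathcal L_{B'}$ and $\mathcal L_{B''}$ form a frame for $\mathcal L_{B'+B''}$. So we may take $P_B$ to be the Kronecker product of the $P_{a_r\otimes b_r}$. If $P'$ is a projection with central entries, then $v\otimes P'$ is a partial isometry from $P'$ to $P_{a\otimes b}\otimes P'$. Removing one factor at a time gives $P_B\sim1$ over $D$, and hence over $C^*(\Gamma)$. Now apply Proposition 2.1. ∎

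### 3.2. Null-homotopic commutators

Fix an irrational $\theta$, and let $\mathcal A_\theta$ be the rotation algebra, with trace $\tau$. It is simple and has nonzero projections of arbitrarily small trace. We use two further standard facts.

1. Every nonzero hereditary subalgebra of $\mathcal A_\theta$ contains a nonzero projection. Indeed, $\mathcal A_\theta$ has real rank zero [EE].
2. If $Q',Q\in\mathcal A_\theta$ are projections with $\tau(Q')\le\tau(Q)$, then $Q'$ is homotopic through projections to a subprojection of $Q$ ([R1] and [R2, §§7–8]).

By repeated use of the second fact, for every projection $Q\neq0$ there are orthogonal projections $Q_j$ with
$$1=Q_1+\dots+Q_r,\qquad\tau(Q_j)\le\tau(Q).\tag{3.1}$$

**Lemma 3.3.** *If unitaries $u,v\in D$ commute with a unital copy of $\mathcal A_\theta$ in $D$, then $[u,v]\simeq1$ in $U(D)$.*

*Proof.* Take (3.1) with $\tau(Q)<\frac12$. Each $Q_j$ is equivalent in $\mathcal A_\theta$ to some $Q_j'\le1-Q_j$. This gives a \*-homomorphism $M_2(C^*(u,v))\to D$ sending $\operatorname{diag}(y,y')$ to $yQ_j+y'Q'_j$. By the Whitehead lemma, $\operatorname{diag}([u,v],1)\simeq1$. Hence $[u,v]Q_j+(1-Q_j)\simeq1$. The product of these unitaries over $j$ is $[u,v]$. ∎

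The next lemma applies even when $D$ has characters. For example, it shows that the central generator of the unitriangular group $UT_4(\mathbb Z)$ is null-homotopic in $U(C^*(UT_4(\mathbb Z)))$.

**Lemma 3.4.** *Let $a,x,t$ be unitaries in $D$. Suppose that $c=[x,a]$ commutes with $a$ and $x$, and that $t$ commutes with $a$. Then $[t,c]\simeq1$ in $U(D)$.*

*Proof.* Choose open arcs $J\ni1$ and $J'\ni\mathbf e(\theta)$ such that $\mu J\cap J=\emptyset$ for all $\mu\in J'$. Choose continuous $f_1,f_2:\mathbb T\to[0,1]$ supported in $J$ and $J'$, and equal to 1 near $1$ and $\mathbf e(\theta)$, respectively. Put $y=f_1(a)f_2(c)$. Since $xax^{-1}=ca$,
$$f_2(c)f_1(a)\,x\,f_1(a)=f_2(c)f_1(a)f_1(ca)\,x=0 .$$
As $t$ commutes with $a$, it follows that
$$y\,x\,y=0,\qquad y\,xt\,y=0.\tag{3.2}$$
Call a unitary $w$ *small* if $y(w-1)=(w-1)y=w-1$. The lemma follows from the next two steps.

*Step 1: if $w$ is small, then $twt^{-1}\simeq w$.*

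Let $u$ be a unitary with $yuy=0$, and put $\kappa=uy-yu^*$. If $z\in D$ satisfies $yz=z$, then $\kappa z=uz$ and $\kappa uz=-z$. So the unitary $R=\exp(\frac\pi2\kappa)\simeq1$ satisfies $Rz=uz$. Taking $z=w-1$ and $z=w^*-1$ gives $RwR^*=uwu^*$. Hence $uwu^*\simeq w$.

By (3.2) this applies to $u=x$ and $u=xt$. In the group $\pi_0U(D)$, the class of $w$ therefore commutes with those of $x$ and $xt$, and hence with that of $t$.

*Step 2: $c$ is homotopic to a product of small unitaries.*

It suffices to prove this in the universal case, the C\*-algebra $E$ of the Heisenberg group $\langle a,x\rangle$. There $c$ is central and $E/I_\theta=\mathcal A_\theta$.

Choose a continuous $\psi:[\theta,\theta+1]\to[0,1]$ with $\psi(\theta)=0$ and $\psi(\theta+1)=1$, such that $\psi(s)=0$ unless $f_2(\mathbf e(s))=1$. For a self-adjoint $h\in E$ whose image in $\mathcal A_\theta$ is a projection, Lemma 3.1 defines a unitary
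$$w(h)=\big(s\mapsto\mathbf e(\psi(s)h)\big)^\flat\in E .$$
By linear interpolation, its homotopy class depends only on the image of $h$. Also $w(uhu^*)=u\,w(h)\,u^*$ for every unitary $u\in E$. Homotopic projections in $\mathcal A_\theta$ are conjugate by a unitary that lifts to a null-homotopic unitary of $E$. So the class of $w(h)$ depends only on the homotopy class of the image projection. Finally, $w(1)$ is a degree-one function of $c$, so $w(1)\simeq c$.

Choose a nonzero $f_0\in C(\mathbb T)_+$ with $f_0f_1=f_0$, a nonzero projection $Q\in\overline{f_0(a)\mathcal A_\theta f_0(a)}$, and a decomposition (3.1). Lift $\sum_jjQ_j$ to a self-adjoint $h\in E$. Put $h_j=\chi_j(h)$, where $(\chi_j)$ is a partition of unity on $\mathbb R$ with $\chi_j(i)=\delta_{ij}$ for $1\le i\le r$. The $h_j$ commute, lift the $Q_j$, and sum to 1. Hence
$$c\simeq w(1)=w(h_1)\cdots w(h_r).$$

Each $Q_j$ is homotopic to a subprojection of $Q$, which has a self-adjoint lift $k_j\in\overline{f_0(a)Ef_0(a)}$. So $w(h_j)\simeq w(k_j)$. We have $f_1(a)k_j=k_jf_1(a)=k_j$, and $f_2(c)\equiv1$ modulo $I_s$ whenever $\psi(s)\ne0$. Checking modulo each $I_s$ shows that $w(k_j)$ is small. ∎

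## 4. A twist that does not split

Let $A$ be free abelian with basis $a_1,a_2,p,q,c_1,c_2$. Put
$$A'=\langle p,q,c_1,c_2\rangle,\qquad A''=\langle c_1,c_2\rangle,\qquad B_0=a_1\otimes c_1+a_2\otimes c_2+p\otimes q .$$
The tensor $B_0$ is admissible for the group $\mathrm{Sp}(A)\cong\mathrm{Sp}_6(\mathbb Z)$ that fixes its antisymmetrization.

For $i=1,2$, define endomorphisms of $A$ as follows. Basis vectors that are not listed go to 0.
$$X_i:\ a_i\mapsto p,\ \ q\mapsto-c_i;\qquad Y_i:\ a_i\mapsto q,\ \ p\mapsto c_i;$$
$$Z_i:\ a_i\mapsto c_i;\qquad Z_{12}:\ a_1\mapsto c_2,\ \ a_2\mapsto c_1 .$$
Each has square zero, and all triple products vanish. They span a 7-dimensional Lie algebra $\mathfrak k$, whose nonzero brackets are
$$[Y_i,X_i]=2Z_i,\qquad[Y_1,X_2]=[Y_2,X_1]=Z_{12}.$$

For odd $n$, let $K(n)$ be the group generated by
$$x_i=1+nX_i,\qquad y_i=1+nY_i,\qquad z_i=1+nZ_i\qquad(i=1,2).$$
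The $z_i$ are central in $K(n)$, and
$$[y_1,x_1]=z_1^{2n},\qquad[y_1,x_2]=[y_2,x_1].\tag{4.1}$$
Direct substitution in $B_0$ gives
$$S_{x_i}=0,\qquad S_{y_i}=n(q\otimes c_i+c_i\otimes q),\qquad S_{z_i}=n\,c_i\otimes c_i .$$
Thus $K(n)\subset \mathrm{Sp}(A)$, and the cocycle $d_0$ of $B_0$ satisfies $d_0(x_i)=d_0(y_i)=0$ and $d_0(z_i)=\frac12c_i+A$.

**Lemma 4.1.** *For odd $n$, no 1-cocycle $\delta:K(n)\to A\otimes\mathbb Q_2$ is congruent to $d_0$ modulo $A\otimes\mathbb Z_2$.*

*Proof.* Let $\delta$ be any 1-cocycle. Put $u_i=\delta(x_i)$, $v_i=\delta(y_i)$ and $w_i=\delta(z_i)$, and denote coordinates by superscripts.

Commuting elements $g,h$ satisfy $(g-1)\delta(h)=(h-1)\delta(g)$. For the pairs $(x_i,z_j)$ and $(y_i,z_j)$ this reads
$$w_j^{a_i}\,p-w_j^q\,c_i=u_i^{a_j}\,c_j,\qquad w_j^{a_i}\,q+w_j^p\,c_i=v_i^{a_j}\,c_j .$$
Taking $i\ne j$ gives $w_j^p=w_j^q=0$. The same equations then show that all $u_i,v_i,w_i$ lie in $A'\otimes\mathbb Q_2$.

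The element $g=[y_j,x_i]$ acts trivially on $A'$. Applying $\delta$ to $y_jx_i=g\,x_iy_j$ therefore gives
$$\delta([y_j,x_i])=n(Y_ju_i-X_iv_j)=n(u_i^p\,c_j+v_j^q\,c_i).$$
Comparing coefficients of $c_2$ in the second relation of (4.1) gives $v_1^q=u_1^p$. The first relation then gives $2n\,w_1=2n\,u_1^p\,c_1$, so $\delta(z_1)=u_1^p\,c_1$.

If $\delta\equiv d_0$, then $u_1^p\in\mathbb Z_2$, and so $\delta(z_1)\in A\otimes\mathbb Z_2$. This contradicts $d_0(z_1)=\frac12c_1+A$. ∎

## 5. Proof of Theorem A

### The groups

Let $R=\mathbb Z[\varepsilon_1,\varepsilon_2]/(\varepsilon_1^2,\varepsilon_2^2)$. Let $T\cong\mathbb Z^2$ be generated by the units $t_i=1+\varepsilon_i$. Put
$$L=K(1)\times T,\qquad M=\big(A''\oplus A'\varepsilon_1\oplus A'\varepsilon_2\oplus A\varepsilon_1\varepsilon_2\big)\oplus A .$$
The sum in parentheses is an $L$-submodule of $A\otimes R$. On the last summand $T$ acts trivially.

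Let $\iota:A\to M$ be the map $a\mapsto a\varepsilon_1\varepsilon_2$, and let $B=(\iota\otimes\iota)B_0$. This tensor is admissible, because $T$ fixes $\iota(A)$ pointwise. We take $G=\Gamma$ and $H=\Gamma_B$.

Both groups are finitely generated and torsion-free, of Hirsch length $22+7+2=31$. Give the $a_i$ weight 0, give $p,q,\varepsilon_1,\varepsilon_2$ weight 1, and give the $c_i$ weight 2. The weights in the parenthesized summand are $2,3,4$, and those in the last summand are $0,1,2$.

The augmentation ideal $I$ of $\mathbb ZL$ raises weights, so $I^3M=0$. The lower central series satisfies
$$\gamma_j(\tfrac12M\rtimes L)\subset I^{j-1}(\tfrac12M)\rtimes\gamma_j(L),$$
and $L$ has class 2. So both groups have class at most 3. The class is exactly 3, since both contain $M\rtimes T$, in which $[t_2,[t_1,c_1]]=\iota(c_1)$ for $c_1\in A''$.

### The C\*-algebras are isomorphic

We verify the hypotheses of Proposition 3.2 with $N=M\rtimes T$. Its centre contains $\iota(A)$. Elements of $M$ are written additively.

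*The terms $\iota(a_i)\otimes\iota(c_i)$.* Apply Lemma 3.4 in $C^*(N)$ with
$$a=t_1,\qquad x=c_i\in A'',\qquad t=t_2 .$$
Then $c=[x,a]=-c_i\varepsilon_1$ commutes with $a$ and $x$, and $[t,c]=-\iota(c_i)$. So $\iota(c_i)$ is null-homotopic in $U(C^*(N))$, and hence in every quotient.

*The term $\iota(p)\otimes\iota(q)$.* Pass to the quotient of $C^*(N)$ in which $\iota(p)=\mathbf e(\theta)$, with $\theta$ irrational. Since $[t_1,p\varepsilon_2]=\iota(p)$, the images of $t_1$ and $p\varepsilon_2$ generate a unital copy of $\mathcal A_\theta$. Both commute with $t_2$ and with $q\varepsilon_1$. By Lemma 3.3, $\iota(q)=[t_2,q\varepsilon_1]$ is null-homotopic in this quotient.

Proposition 3.2 now gives $C^*(G)\cong C^*(H)$.

### The pro-2 completions are not isomorphic

Over $\mathbb Q_2$, both groups have the Lie algebra $\mathfrak g=\mathfrak m\rtimes\mathfrak l$, where
$$\mathfrak m=M\otimes\mathbb Q_2,\qquad\mathfrak l=\mathfrak k\oplus\langle\varepsilon_1,\varepsilon_2\rangle .$$

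**Lemma 5.1.** *The only abelian subalgebra of $\mathfrak g$ of dimension 22 is $\mathfrak m$.*

*Proof.* Let $\mathfrak a$ be an abelian subalgebra with nonzero image $\mathfrak b$ in $\mathfrak l$. Then $\mathfrak a\cap\mathfrak m$ lies in the common kernel $\mathfrak m^{\mathfrak b}$ of $\mathfrak b$. It therefore suffices to show that $\operatorname{codim}\mathfrak m^{\mathfrak b}>\dim\mathfrak b$.

Let $\mathfrak z=\langle Z_1,Z_2,Z_{12}\rangle$ and $\mathfrak b_0=\mathfrak b\cap\mathfrak z$. On each of the two copies of $A$ in $M$, the algebra $\mathfrak z$ acts as the space of symmetric $2\times2$ matrices $A/A'\to A''$. So $\operatorname{codim}\mathfrak m^{\mathfrak b_0}$ is at least 2 if $\dim\mathfrak b_0=1$, and equals 4 if $\dim\mathfrak b_0\in\{2,3\}$. This settles the case $\mathfrak b=\mathfrak b_0$. It also gives $\operatorname{codim}\mathfrak m^{\mathfrak b_0}\ge\dim\mathfrak b_0$ in all cases.

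If $\mathfrak b\neq\mathfrak b_0$, it now suffices to find $\beta\in\mathfrak b$ whose rank on
$$\mathfrak m^{\mathfrak z}=\big(A''\oplus A'\varepsilon_1\oplus A'\varepsilon_2\oplus A'\varepsilon_1\varepsilon_2\oplus A'\big)\otimes\mathbb Q_2$$
exceeds $\dim\mathfrak b/\mathfrak b_0$. Note that $\mathfrak b+\mathfrak z$ is abelian, so it does not contain $\mathfrak k$.

Suppose $\mathfrak b\subset\mathfrak k$. Then $\dim\mathfrak b/\mathfrak b_0\le3$. Any $\beta\in\mathfrak b\setminus\mathfrak z$ is nonzero on each of the four copies of $A'$, so it has rank at least 4.

Suppose $\mathfrak b\not\subset\mathfrak k$. Then $\dim\mathfrak b/\mathfrak b_0\le5$. Take $\beta\in\mathfrak b\setminus\mathfrak k$. Since $\mathfrak k$ kills $A''$ and $A'/A''$, the element $\beta$ has rank 4 on the submodule $A''\otimes R$. In the quotient by that submodule, it has rank 2 on $(A'/A'')\otimes\langle\varepsilon_1,\varepsilon_2,\varepsilon_1\varepsilon_2\rangle$. So it has rank at least 6. ∎

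Pro-2 completion, denoted by a bar, is exact on finitely generated nilpotent groups. Thus $\bar G$ and $\bar H$ are extensions of $\bar L$ by $M\otimes\mathbb Z_2$. They are open subgroups of the unipotent group $\exp\mathfrak g$, and each meets $\mathfrak m$ in $M\otimes\mathbb Z_2$.

An isomorphism $\bar G\to\bar H$ would induce an automorphism of $\mathfrak g$. By Lemma 5.1 it would preserve $M\otimes\mathbb Z_2$. Since $\bar G$ splits over this subgroup, so would $\bar H$. Restrict a splitting to $K(1)$ and project onto the $K(1)$-invariant summand $A\varepsilon_1\varepsilon_2$. The result is a cocycle that contradicts Lemma 4.1. Hence $\bar G\not\cong\bar H$, and in particular $G\not\cong H$.

### Large families

Let $F_r$ and $F_r'$ be the quotients of $G$ and $H$ by the subgroups generated by all $2^r$-th powers. These are finite groups with inverse limits $\bar G$ and $\bar H$. If $F_r\cong F'_r$ for every $r$, compactness would give $\bar G\cong\bar H$. So $F_r\not\cong F'_r$ for some $r$.

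By the Krull–Schmidt theorem, the direct products $F_r^{\,j}\times (F'_r)^{n-j}$, for $0\le j\le n$, are pairwise non-isomorphic. Hence so are the groups $G^j\times H^{n-j}$. Each of them has C\*-algebra $C^*(G)^{\otimes n}$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

Let $\Sigma\le\mathrm{Sp}(A)$ and $\Delta\le\mathrm{SL}_3(\mathbb Z)$ be the principal congruence subgroups of level 3. Both are torsion-free, and $K(3)\subset\Sigma$. In this section put
$$T=\begin{pmatrix}1&\mathbb Z^3\\0&\Delta\end{pmatrix}\le\mathrm{SL}_4(\mathbb Z),\qquad L=\Sigma\times T,\qquad M=A\otimes\mathbb Z^4 .$$
Let $f_1,\dots,f_4$ be the standard basis of $\mathbb Z^4$, and let $\iota(a)=a\otimes f_1$. Since $T$ fixes $f_1$, the tensor $B=(\iota\otimes3\iota)B_0$ is admissible. Its cocycle is $\iota\circ d_0$, because 3 is odd. Take $G=\Gamma$ and $H=\Gamma_B$.

*The algebras.* Let $N=M\rtimes T$, whose centre contains $\iota(A)$. For $b\in A$, apply Lemma 3.4 with
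$$a=1+E_{12},\qquad x=1+3E_{23},\qquad t=b\otimes f_3 .$$
Here $c=[x,a]=1-3E_{13}$ commutes with $a$ and $x$, and $t$ commutes with $a$. So $[t,c]=3\iota(b)$ is null-homotopic in $U(C^*(N))$. Proposition 3.2 gives a trace-preserving isomorphism $C^*(G)\cong C^*(H)$.

*Properties of the groups.* Both groups are torsion-free and finitely presented, since $L$ and $M$ are. They are ICC because $L$ acts faithfully on the torsion-free group $M$, and every nonzero element of $M$ has an infinite orbit.

The groups $\mathbb Z^6\rtimes\mathrm{Sp}_6(\mathbb Z)$ and $\mathbb Z^3\rtimes\mathrm{SL}_3(\mathbb Z)$ have property (T), and this property is stable under commensurability and extensions [BHV, Chapter 1]. The group $M\rtimes\Sigma$ is the product, as a set, of its four property (T) subgroups $(A\otimes f_i)\rtimes\Sigma$. So its affine isometric actions on Hilbert spaces have bounded orbits, and it has property (T). It is normal in $G$ with quotient $T$. Hence $G$ has property (T), and so does the commensurable group $H$.

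*Non-isomorphism.* Let $C\cong\mathbb Z^{24}$ be a normal subgroup of $G$ or $H$. By Zariski density, its image in $\Sigma\times\Delta$ is central, and hence trivial. So its image in $L$ lies in $\mathbb Z^3\subset T$.

A nontrivial element of this $\mathbb Z^3$ has fixed subgroup of rank 18 in $M$. If the image of $C$ were nontrivial, $C$ would therefore have rank at most 21. So $C\subset M$.

Thus an isomorphism $G\to H$ would map $M$ onto $M$, and $H$ would split over $M$. Restricting a splitting to $K(3)$ and projecting onto $A\otimes f_1$ contradicts Lemma 4.1. ∎

## 7. Proof of Theorem B

Let $W$ be a finite-dimensional real unipotent representation of a vector group $K$. Then $G(W)=W^*\rtimes K$ is a simply connected nilpotent Lie group. The Fourier transform gives
$$C^*(G(W))\cong C_0(W)\rtimes K .$$
So this C\*-algebra depends only on the topological conjugacy class of the action on $W$.

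Let $k\in\mathbb C$ act on $v=(v_0,v_1,v_2,v_3)\in\mathbb C^4$ by
$$k\cdot v=\Big(v_0,\ \ v_1+kv_0,\ \ v_2+kv_1+\tfrac{k^2}2v_0,\ \ v_3+kv_2+\tfrac{k^2}2v_1+\tfrac{k^3}6v_0\Big).$$

**Lemma 7.1.** *There is a continuous function $f:\mathbb C^4\to\mathbb C$ such that $f(k\cdot v)=f(v)+\bar kv_0$ for all $k$ and $v$.*

*Proof.* Put $h=v_1^2-2v_0v_2$ and $j=v_1v_2-3v_0v_3$. The action is generated by the derivation with $\partial v_0=0$ and $\partial v_i=v_{i-1}$. We have $\partial h=0$ and $\partial j=h$. So $h$ is invariant, and $j(k\cdot v)=j(v)+kh(v)$. Define
$$f(v)=v_0\,\frac{v_0\bar v_1+h\bar j}{|v_0|^2+|h|^2}$$
where the denominator is nonzero, and $f(v)=0$ elsewhere. The transformation law follows by substitution.

The denominator vanishes exactly on the invariant set $\{v_0=v_1=0\}$. We have $|f|\le|v_1|+|j|$, and both $v_1$ and $j$ vanish on that set. Hence $f$ is continuous. ∎

### Dimension 11

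For $\sigma\in\{0,1\}$, let $U_\sigma=\mathbb C^4\times\mathbb R$, with the real-linear unipotent action of $\mathbb C$ given by
$$k\cdot(v,u)=\big(k\cdot v,\ u+\sigma\operatorname{Re}(\bar kv_0)\big).$$
The map $(v,u)\mapsto(v,\,u+\operatorname{Re}f(v))$ is an equivariant homeomorphism $U_0\to U_1$. So $C^*(G(U_0))\cong C^*(G(U_1))$.

The actions are faithful, so the centre of $G(U_\sigma)$ is the space of invariant real-linear forms on $U_\sigma$. The form $\operatorname{Re}\sum\alpha_iv_i+\beta u$ is invariant exactly when
$$\alpha_2=\alpha_3=0\quad\text{and}\quad\alpha_1k+\sigma\beta\bar k=0\ \text{ for all }k\in\mathbb C .$$
The last condition means $\alpha_1=\sigma\beta=0$. So the centre has dimension 3 for $\sigma=0$ and dimension 2 for $\sigma=1$.

### A continuum in dimension 22

For $s\ge1$, let $\phi_s(x+iy)=x+isy$. Let $\mathbb C^2$ act on $W_s=\mathbb C^4\times\mathbb C^4\times\mathbb C$ by
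$$(k,l)\cdot(v,w,u)=\big(k\cdot v,\ l\cdot w,\ u+\bar kv_0+\phi_s(\bar lw_0)\big).$$
The shear $u\mapsto u+f(v)+\phi_s(f(w))$ conjugates the action that leaves $u$ unchanged to this one. So all the algebras $C^*(G(W_s))$ are isomorphic.

It remains to recover $s$ from the Lie algebra $\mathfrak g_s=W_s^*\rtimes\mathbb C^2$. The following subspaces are preserved by isomorphisms:

- the centre $\mathfrak z$, which consists of the real-linear forms in $v_0,w_0$;
- $\gamma_3=[\mathfrak g_s,[\mathfrak g_s,\mathfrak g_s]]$, which consists of the forms in $v_0,v_1,w_0,w_1$;
- the second centre $\mathfrak z_2$, which consists of the forms in $v_0,v_1,w_0,w_1,u$;
- $W_s^*$, which is the centralizer of $\gamma_3$.

Through the bracket, each element of $\mathfrak z_2$ defines a real-bilinear form on $(\mathfrak g_s/W_s^*)\times\mathfrak z^*=\mathbb C^2\times\mathbb C^2$. In the variables $(k,l)$ and $(v_0,w_0)$, these forms are
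$$\operatorname{Re}(\alpha kv_0+\beta lw_0)+\psi\big(\bar kv_0+\phi_s(\bar lw_0)\big),\qquad\alpha,\beta\in\mathbb C,\quad\psi\in\operatorname{Hom}_{\mathbb R}(\mathbb C,\mathbb R).$$
Call this space $\mathcal S_s$. The forms coming from $\gamma_3$ make up the subspace $\mathcal S$ where $\psi=0$.

An isomorphism $\mathfrak g_s\cong\mathfrak g_{s'}$ yields real-linear automorphisms $P,Q$ of the two copies of $\mathbb C^2$ that preserve $\mathcal S$ and match $\mathcal S_s$ with $\mathcal S_{s'}$. The nonzero degenerate forms in $\mathcal S$ are those with $\alpha\beta=0$, and their kernels are the coordinate axes. So $P$ and $Q$ either both preserve the axes or both exchange them.

On each axis, preservation of $\mathcal S$ means that $P(k)Q(z)=R(kz)$ for a real-linear map $R$. Then $P/P(1)=Q/Q(1)=R/R(1)$ is real-linear and multiplicative, so it is the identity or complex conjugation. Consequently $\overline{P(k)}Q(z)$ is obtained from $\bar kz$ by a linear similarity of the plane $\mathbb C$.

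The real and imaginary parts of $kv_0$, $lw_0$, $\bar kv_0$ and $\bar lw_0$ are linearly independent bilinear forms. So $\mathcal S_s/\mathcal S$ is a space of linear forms in $(\bar kv_0,\bar lw_0)$, namely the annihilator of the graph $\{(-\phi_s(\zeta),\zeta):\zeta\in\mathbb C\}$. It follows that
$$\phi_{s'}=\sigma_1\,\phi_s^{\pm1}\,\sigma_2$$
for linear similarities $\sigma_1,\sigma_2$. The ratio of the larger to the smaller singular value is $s'$ on the left and $s$ on the right. Hence $s=s'$. ∎

## 8. What remains open

We do not claim that the Hirsch length 31 or the dimension 11 is minimal. The groups in Theorem A are commensurable. We do not know whether the C\*-algebra of a finitely generated torsion-free nilpotent group always determines its commensurability class.

## References

[BB1] I. Beltiță and D. Beltiță, *On the isomorphism problem for C\*-algebras of nilpotent Lie groups*, arXiv:1804.05562.

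[BB2] I. Beltiță and D. Beltiță, *C\*-rigidity of the Heisenberg group*, arXiv:2407.09937.

[BHV] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[CHS] J. Curda, S. Hua and R. Slutsky, *C\*-algebras constructed using acyclic groups*, arXiv:2611.21817.

[CKRW] D. Crocker, A. Kumjian, I. Raeburn and D. P. Williams, *An equivariant Brauer group and actions of groups on C\*-algebras*, J. Funct. Anal. 146 (1997), 151–184.

[EE] G. A. Elliott and D. E. Evans, *The structure of the irrational rotation C\*-algebra*, Ann. of Math. 138 (1993), 477–501.

[EG] P. Etingof and S. Gelaki, *Isocategorical groups*, Internat. Math. Res. Notices (2001), 59–76.

[ER] C. Eckhardt and S. Raum, *C\*-superrigidity of 2-step nilpotent groups*, Adv. Math. 338 (2018), 175–195; arXiv:1801.06974.

[EW] S. Echterhoff and D. P. Williams, *Central twisted transformation groups and group C\*-algebras of central group extensions*, Indiana Univ. Math. J. 51 (2002).

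[Om] T. Omland, *Free nilpotent groups are C\*-superrigid*, Proc. Amer. Math. Soc. 148 (2020), 283–287; arXiv:1803.10208.

[R1] M. A. Rieffel, *The cancellation theorem for projective modules over irrational rotation C\*-algebras*, Proc. London Math. Soc. 47 (1983), 285–302.

[R2] M. A. Rieffel, *Projective modules over higher-dimensional non-commutative tori*, Canad. J. Math. 40 (1988), 257–338.

[Ro] J. Rosenberg, *The C\*-algebras of some real and p-adic solvable groups*, Pacific J. Math. 65 (1976), 175–192.

[Sc] S. Scheinberg, *Homeomorphism and isomorphism of abelian groups*, Canad. J. Math. 26 (1974), 1515–1519.

[Zh] S. Zhou, *ICC property (T) groups without W\*-superrigidity*, arXiv:2608.02327.
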